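# Stochastic Scheduling with Ex-Ante Capacity Constraints: An Approximation Scheme and a Logarithmic Price of Variability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-preemptive scheduling of jobs with independent random durations on identical machines, with release dates, to minimize the expected total weighted completion time. Since the work of Möhring, Schulz and Uetz (1999), guarantees for this problem have been stated in terms of a bound Δ on the squared coefficients of variation. The best known dependence is O(√Δ) without release dates and O(Δ) with them. No approximation scheme was known for any fixed Δ > 0.

We give one. For every ε > 0, a (1+ε)-approximate policy can be computed in time f(Δ, ε)·poly(input), for any number of machines. This settles the approximability of the problem under bounded variability. We also give an O(log(2+Δ))-approximation in polynomial time, and this order is optimal among list policies. Both results build on imposing machine capacity only ex ante and rounding the resulting linear program.

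## 1. Introduction

Hospitals, repair shops and computing clusters commit parallel resources to tasks of uncertain length. A task usually cannot be interrupted, so one long task can take a resource away from everything waiting behind it. A scheduler may react to the durations it has seen, but it must start each task before learning that task's duration.

The standard model is $P\,|\,r_j\,|\,\mathbb E[\sum w_jC_j]$. Its deterministic version has approximation schemes (Afrati et al. 1999, Skutella and Woeginger 2000). For the stochastic version, Möhring et al. (1999) obtained ratios linear in Δ, and later work mainly improved the constants. Recently, von Aspern et al. (2026) reached $1+(1+\Delta)/(3+\sqrt{7+2\Delta})$ for $\Delta\ge1$ without release dates. For exponential durations this is 4/3.

Two natural families of policies cannot close the gap. Fixed assignments of jobs to machines lose Ω(Δ) (Skutella et al. 2016). Indices computed from each job in isolation lose $\Omega(\Delta^{1/4})$ (Eberle et al. 2019). This leads to our research question.

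> *Can a policy that is arbitrarily close to optimal be computed efficiently when variability is bounded? How much must an efficient policy lose as variability grows?*

We adopt the ex-ante viewpoint of Aminian, Manshadi and Niazadeh (2025). They show that constraints required only in expectation preserve the index structure of Markovian search, provided that the indices are adjusted by dual prices and ties are broken at random. We impose such constraints on machine capacity, and our LP solutions have a similar form. The prices carry the information about other jobs that an isolated index lacks. Capacity must still hold on every sample path, and restoring it is our main task.

**Basic Model – Many Machines (Section 2).** Suppose that the number of machines is large relative to Δ. Each job draws a planned start time from a lottery over the minimizers of its adjusted index. A small reserve of machines absorbs the jobs whose plans fail. This policy is near-optimal (Theorem 1).

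**General Model – Any Number of Machines (Section 3).** With few machines, individual outcomes matter. We show that it suffices to react to a bounded number of jobs at a time, while all other jobs are represented by their expected workloads. Together with Section 2, this gives our first main result, the approximation scheme (Theorem 2).

**High Variability – Safety Margins (Section 4).** For large Δ, we tighten the ex-ante constraints by a Poisson safety margin at every time scale. The tightened program remains within a constant factor of a lower bound on every adaptive policy. Rounding it gives our second main result, an O(log(2+Δ))-approximation (Theorem 3).

**Algorithmic & Managerial Takeaway.** A large system needs only time-varying machine prices and a small reserve. A fixed priority list tolerates very high variability if its priorities account for the risk that all machines become blocked.

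Further related work, and the origins of the techniques we borrow, appear in Section EC.1. Complete proofs are in Sections EC.2–EC.4.

## 2. Many Machines with Ex-Ante Capacity Constraints

### 2.1. Setting and Notations

There are $n$ jobs and $m\le n$ identical machines. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$, and a duration $P_j\ge0$ with mean $\mu_j>0$. Durations are independent and satisfy $\mathrm{Var}[P_j]\le\Delta\mu_j^2$. We write $D=1+\Delta$. The inequality $(z-x)^+\le z^2/(4x)$ and the Paley–Zygmund inequality give

$$\mathbb E(P_j-x)^+\le \frac{D\mu_j^2}{4x}\quad(x>0),\qquad \Pr[P_j>\mu_j/2]\ge\frac1{4D}.\tag{1}$$

A *policy* starts job $j$ on a free machine at a time $S_j\ge r_j$. The job occupies that machine during $[S_j,C_j)$, where $C_j=S_j+P_j$. Policies may randomize and may leave machines idle. They are *non-anticipatory*: they observe only what has happened so far. In particular, $P_j$ is independent of the history up to and including the decision to start $j$. Let OPT be the infimum of $\mathbb E\sum_jw_jC_j$ over all policies.

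Running times refer to explicitly given, finitely supported distributions, and they include all computation done while the policy runs. The performance guarantees do not use finite support. They therefore also cover, for example, exponential durations. Throughout, $\varepsilon\in(0,1/2]$.

### 2.2. Ex-Ante Capacity and Dual-based Adjustments

A *plan* gives each job a random time $\tau_j\ge r_j$, independent of everything else. Its *cost* is $\sum_jw_j(\mathbb E\tau_j+\mu_j)$. Its *load* at time $t$ is $\sum_j\Pr[\tau_j\le t<\tau_j+P_j]$. By non-anticipation, the marginal start times of any policy form a plan with the same cost and with load at most $m$.

Set $\delta=\varepsilon/D$ and $\gamma=\varepsilon\delta/16$. Use the grid $g_0(1+\gamma)^i$, where $g_0=\varepsilon\min_j\mu_j$, ending at the first point $g_{\max}\ge\sum_j(r_j+\mu_j)/\gamma$. For each job, let $(x_{jg})_g$ be a probability distribution on the grid points $g\ge r_j$. Consider

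$$\min\ \sum_{j,g}w_j\,g\,x_{jg}\quad\text{s.t.}\quad \sum_{j,g}x_{jg}\,\mathbb E\big|[g,g+P_j)\cap[a,b]\big|\le m\big((1+\gamma)b-a\big)\tag{LP-plan}$$

for all grid points $a<b$, where $|\cdot|$ denotes length.

The optimal multipliers add up to a step function $\lambda(t)$, the price of a machine at time $t$. By complementary slackness, job $j$ uses only minimizers of its *dual-adjusted index*

$$w_j\,g+\mathbb E\int_g^{g+P_j}\lambda(t)\,dt.$$

The lottery $x$ breaks ties so that the ex-ante constraints hold. A random stretch then turns the interval constraints into pointwise ones.

**Proposition 1 (Near-optimal Plan).** *Draw $g_j$ from an optimal solution of (LP-plan), draw $U_j$ uniformly from $[1-\varepsilon,1]$, and set $\tau_j=g_j/U_j$. This plan has cost at most $(1+O(\varepsilon))\mathrm{OPT}$ and load at most $(1+\delta/4)m$ at all times.*

### 2.3. A Near-optimal Policy

**Algorithm 1: Dual-adjusted Plan with Reserve (DPR)**

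1. Draw the times $\tau_j$ of Proposition 1. Independently *divert* each job with probability $\delta$.
2. Set aside $\lceil\delta m/4\rceil$ reserve machines.
3. At time $\tau_j$, start an undiverted job $j$ on a free non-reserve machine. If there is none, the job is *blocked*.
4. A diverted or blocked job joins the reserve queue at time $\sigma_j=\tau_j+\mu_j$. Serve this queue first-come, first-served.

**Theorem 1 (Many Machines).** *If $m\ge64\delta^{-2}\ln(1/\delta)$, then DPR has expected cost at most $(1+O(\varepsilon))\mathrm{OPT}$. It runs in time polynomial in the input size and $D/\varepsilon$.*

Diversion frees more capacity than the reserve uses, which makes blocking rare. A reserve job may be delayed by a factor $O(D)$, but a job enters the reserve only with probability $O(\varepsilon/D)$.

## 3. An Approximation Scheme for Any Number of Machines

By Theorem 1, we may now assume that $m$ is bounded in terms of Δ and ε. Set $K=\lceil2mD^2/\varepsilon\rceil$ and $B=K+5$.

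### 3.1. Simulation and Truncation

We use two devices to simulate one policy by another.

- **Ghosts.** If the simulated policy starts a job that we do not wish to run, we give it an independent sample of that job's duration.
- **Pauses.** We may stop the simulated clock while real jobs keep running. A job's real elapsed time is then at least its simulated elapsed time, so each simulated completion is known when it is due. Release dates remain satisfied.

**Proposition 2 (Truncation).** *Let $\bar P_j=\min\{P_j,K\mu_j\}$. Any policy for the durations $\bar P_j$ can be run on the true durations while increasing $\mathbb E\sum_jw_jS_j$ by a factor of at most $1+\varepsilon$.*

By (1), $\mathbb E\bar P_j\ge\mu_j/2$, and hence $\bar P_j\le2K\,\mathbb E\bar P_j$.

### 3.2. A Single Window

A *window of scale $T$* has length $BT$ and begins with all machines free. A policy for the window may leave jobs unstarted. Let $\hat S_j$ be the start time of job $j$ within the window, or $BT$ if it is not started.

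**Proposition 3 (Additive Scheme for a Window).** *Consider jobs of total weight $W$ whose durations surely satisfy $P_j\le2K\,\mathbb EP_j$ and $P_j\le KT$. For $\eta\in(0,1)$, one can compute in time $f(m,K,\eta)\cdot\mathrm{poly}(\text{input})$ a policy that finishes every job it starts by time $BT$ and satisfies*

$$\mathbb E\sum_jw_j\hat S_j\le\mathbb E\sum_jw_j\hat S_j^{\pi}+\eta TW$$

*for every policy $\pi$ that starts jobs only during $[0,T]$.*

*Proof sketch.* Only boundedly many jobs are heavy. Light jobs are either negligible or short, and the short ones can be bundled into nearly deterministic packets. A dynamic program of bounded size schedules the heavy jobs and the packets. The full proof is in Section EC.3.

### 3.3. The Restarted Window Policy

**Algorithm 2: Restarted Window Policy (RWP)**

1. Work with the truncated durations, using Proposition 2.
2. Let $N=\lceil B/\varepsilon\rceil$ and draw $u$ uniformly from $\{0,\dots,N-1\}$. Set $T_k=2^{u+(k-1)N}\varepsilon\min_j\mu_j$ for $k\ge0$.
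3. For $k=1,2,\dots$, run a window of scale $T_k$. Apply Proposition 3, with $\eta=2^{-N}$, to the unstarted jobs with $\mu_j\le T_k$. Measure release dates from the beginning of the window.
4. In the first window with $T_{k-1}\ge\sum_j(r_j+K\mu_j)$, instead run all remaining jobs one after another.

**Theorem 2 (Approximation Scheme).** *RWP has expected cost at most $(1+O(\varepsilon))\mathrm{OPT}$. Consequently, for any number of machines, $P\,|\,r_j\,|\,\mathbb E[\sum w_jC_j]$ admits a $(1+\varepsilon)$-approximate randomized policy with running time $f(\Delta,\varepsilon)\cdot\mathrm{poly}(\text{input})$.*

The degree of the polynomial does not depend on Δ or ε. A fully polynomial scheme is impossible unless P = NP, because the case Δ = 0 is strongly NP-hard (Lenstra et al. 1977).

## 4. High Variability and Ex-Ante Safety Margins

The function $f$ grows very quickly, so we next allow only polynomial time. We assume $m\ge2$. For one machine, Möhring et al. (1999) already give a constant ratio for all distributions.

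### 4.1. Ex-Ante Constraints at Every Time Scale

Each job will receive a *key* $\kappa$, which serves as a target completion time. Keys $\kappa$ and scales $T$ are powers of two. Roughly, we require that the jobs with key at most $\kappa$ block all machines for a time $T$ with probability at most $\kappa/T$. Define

$$Q(\lambda)=\Pr[\mathrm{Poisson}(\lambda)\ge m],\qquad p_{jT}=\Pr[P_j>T],\qquad v_{jT}=\frac{\mathbb E[P_j\mathbf 1\{P_j\le T\}]}{T}.$$

For $q\le1/2$, use bisection to find a rational $b(q)$ with $q\le Q(b(q))\le3q/2$. Let $\bar D$ be the power of two in $[128D,256D)$. Let $\kappa_{\max}$ be the least power of two that is at least $\sum_j(r_j+\mu_j)$.

For each job, let $(x_{j\kappa})_\kappa$ be a distribution on the keys in $[r_j+\mu_j,\kappa_{\max}]$. Consider

$$\min\ \sum_{j,\kappa}w_j\,\kappa\, x_{j\kappa}\quad\text{s.t.}\quad L_{\kappa T}:=\sum_j\Big(p_{jT}\sum_{\kappa'\le\kappa}x_{j\kappa'}+\tfrac12v_{jT}\,x_{j\kappa}\Big)\le b(\kappa/T)\tag{LP-safe}$$

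for all keys $\kappa$ and all scales $2\kappa\le T\le\bar D^2\kappa$.

Long outcomes count against every later key, whereas short outcomes count only against their own. With optimal multipliers $\lambda_{\kappa T}$, job $j$ randomizes among the minimizers of

$$w_j\kappa+\sum_{\kappa'\ge\kappa}\sum_T\lambda_{\kappa'T}\,p_{jT}+\tfrac12\sum_T\lambda_{\kappa T}\,v_{jT}.$$

An adaptive policy need not keep such margins, since it can react after long jobs appear. The next result shows that the margins are nevertheless cheap.

**Proposition 4 (Cost of Safety Margins).** *For every policy $\pi$, (LP-safe) has a feasible solution with $\sum_\kappa\kappa x_{j\kappa}\le36\,\mathbb EC_j^\pi$ for every job $j$.*

### 4.2. The Safety-margin List Policy

**Algorithm 3: Safety-margin List Policy (SLP)**

1. Solve (LP-safe) and independently draw a key $\kappa_j$ for each job.
2. Order the jobs by key, breaking ties by name.
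3. Start each job $j$ at the first time $t\ge\kappa_j$ at which all earlier jobs have started and a machine is free.

**Theorem 3 (Logarithmic Price of Variability).** *SLP runs in polynomial time and satisfies $\mathbb EC_j\le O(\log(2+\Delta))\sum_\kappa\kappa x_{j\kappa}$ for every job. It is therefore an $O(\log(2+\Delta))$-approximation.*

A *list policy* fixes in advance, possibly at random, the order in which the jobs start. Hwang (2026) showed that list policies can lose a logarithmic factor. We record a short version of this phenomenon in terms of Δ.

**Proposition 5 (Tightness among List Policies).** *For arbitrarily large Δ, there are instances with two machines, unit weights and no release dates on which every list policy costs $\Omega(\log\Delta)\cdot\mathrm{OPT}$.*

## 5. Conclusion and Future Directions

Under bounded variability, stochastic scheduling on identical machines has an approximation scheme, as its deterministic version does. When variability is unbounded, ex-ante constraints with safety margins reduce the loss from a power of Δ to its logarithm.

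We do not obtain a polynomial-time constant ratio that is independent of Δ. By Proposition 5, such a policy would have to reorder jobs adaptively. Our function $f$ is also far too large for practical use, and reducing it is a natural next step.

# Electronic Companion

## EC.1. Further Related Work

*Guarantees in terms of Δ.* Megow et al. (2006), Schulz (2008) and Jäger and Skutella (2018) refined the linear bounds of Möhring et al. (1999). The O(√Δ) bound of von Aspern et al. (2026) is for ordering by $w_j/\mu_j$, and it is tight up to a constant for that rule. Exact optimization is #P-hard (Moseley et al. 2026).

*Guarantees independent of Δ.* For unit weights, Im et al. (2015) give an $O(\log^2n+m\log n)$-approximation. More is known for unit weights and Bernoulli durations. Gupta et al. (2023) give an $\tilde O(\sqrt m)$-approximation, Antoniadis et al. (2025) give an approximation scheme for a bounded number of sizes, and Hwang (2026) gives a quasi-polynomial scheme. These results are incomparable with ours.

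*Techniques.* We take the ex-ante viewpoint from Aminian et al. (2025), and our LP solutions resemble their dual adjustment with randomized tie-breaking, although we invoke none of their theorems. (LP-plan) is a compact form of the time-indexed relaxation of Skutella et al. (2016). Im et al. (2015) used randomized LP rounding to obtain a constant ratio with extra machines. Restarting at randomly shifted scales follows Sitters (2014). Bundling small jobs and discarding an intermediate scale are standard in deterministic schemes. The batch analysis in Theorem 3 follows the free-time viewpoint of Gupta et al. (2023). Lemma EC.2 is a Poisson form of an inequality of Bentkus (2004).

## EC.2. Missing Proofs of Section 2

**Proof of Proposition 1.** Multiplying all planned times by $\alpha\ge1$ does not increase the maximum load. Indeed, $\alpha s\le t<\alpha s+P$ implies $s\le t/\alpha<s+P$.

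Given any policy, the times $(1+\gamma)(S_j+g_0)$ therefore have load at most $m$. Round each of them down to the grid. The rounded time is at least $r_j$. If it is below a grid point $b$, it has moved by at most $\gamma b$. Thus the rounded work in $[a,b]$ is at most the unrounded work in $[a,(1+\gamma)b]$, and the rounded times are feasible for (LP-plan). Since $g_0\le\varepsilon\mu_j$ and $1/U_j\le1+2\varepsilon$, the cost bound follows.

If $\tau_j\le t<\tau_j+P_j$, then $g_j\le U_jt<g_j+P_j$. So the load at $t$ is at most the expected work of the LP solution in $[(1-\varepsilon)t,t]$, divided by $\varepsilon t$.

- For $t\le g_0$, this is zero.
- For $t>g_{\max}$, it is at most $\sum_j\mu_j/(\varepsilon t)\le1$.
- Otherwise, enclose $[(1-\varepsilon)t,t]\cap[g_0,\infty)$ between grid points $a\ge(1-\varepsilon-\gamma)t$ and $b\le(1+\gamma)t$. The work is at most $m(\varepsilon+4\gamma)t$, so the load is at most $(1+\delta/4)m$. ∎

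**Proof of Theorem 1.** *Step 1: volume.* Let $V(t)=\sum_i\mu_i\Pr[\sigma_i\le t]$. If $\sigma_i\le t$, the plan places the first $\min\{P_i,D\mu_i\}$ units of job $i$ within $[0,Dt]$. By (1), their expectation is at least $3\mu_i/4$. The load is at most $9m/8$, so $V(t)\le2mDt$.

*Step 2: blocking.* Fix $i\ne j$ and condition on $\tau_i$ and $\tau_j$. If $j$ is blocked, then at least

$$m-\lceil\delta m/4\rceil-1\ge(1-\delta/2)m$$

undiverted jobs $l\notin\{i,j\}$ satisfy $\tau_l\le\tau_j<\tau_l+P_l$. Here we used $\delta m\ge8$. The number of such jobs is a sum of independent indicators with mean at most $(1-\delta)(1+\delta/4)m\le(1-3\delta/4)m$. By Bernstein's inequality, $j$ is blocked with probability at most $e^{-\delta^2m/32}\le\delta^2$.

Let $\mathcal R$ be the set of reserve jobs. It follows that

$$\Pr[j\in\mathcal R\mid\tau_j]\le2\delta,\qquad\Pr[i,j\in\mathcal R\mid\tau_i,\tau_j]\le3\delta^2.$$

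*Step 3: waiting.* While $j$ waits in the reserve queue, every reserve machine runs a job $i$ with $\sigma_i\le\sigma_j$. The event $\{i,j\in\mathcal R\}$ does not depend on $P_i$, because a reserve job never affects the other machines. Hence

$$\mathbb E[C_j\mid\tau_j]\le\sigma_j+2\delta\mu_j+\frac{3\delta^2V(\sigma_j)}{\delta m/4}\le(1+26\varepsilon)\sigma_j.$$

Multiply by $w_j$, sum over the jobs, and apply Proposition 1. ∎

## EC.3. Missing Proofs of Section 3

**Proof of Proposition 2.** Simulate the given policy. Whenever a job $i$ reaches simulated age $K\mu_i$ and is still running, pause until it finishes. Let $S_j$ denote the simulated start times and put $U(t)=\sum_jw_j\mathbf 1\{S_j>t\}$. Then $\int_0^\infty U=\sum_jw_jS_j$.

The pause caused by $i$ lasts at most $(P_i-K\mu_i)^+$ and delays a weight of at most $U_i:=U(S_i+\mu_i/2)$. Given $P_i>\mu_i/2$, the simulated history through time $S_i+\mu_i/2$ is independent of $P_i$. By (1),

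$$\mathbb E\big[(P_i-K\mu_i)^+U_i\big]\le\frac{D^2\mu_i}{K}\,\mathbb E\big[\mathbf 1\{P_i>\mu_i/2\}\,U_i\big].$$

Since $U$ is nonincreasing, $(\mu_i/2)\mathbf 1\{P_i>\mu_i/2\}U_i$ is at most the integral of $U$ over the simulated run of $i$. At most $m$ runs overlap. The total expected weighted delay is therefore at most $(2mD^2/K)\,\mathbb E\int_0^\infty U\le\varepsilon\,\mathbb E\sum_jw_jS_j$. ∎

**Proof of Proposition 3.** Normalize $T=W=1$. Minimizing the cost is equivalent to maximizing

$$\Phi=\mathbb E\sum_jw_j(B-\hat S_j)=\mathbb E\int_0^B(\text{weight started by time }s)\,ds.$$

Delaying all starts by $\xi$, or discarding an expected weight of $\xi$, lowers $\Phi$ by at most $B\xi$. We incur an absolute constant number of such losses. It thus suffices to take $\xi\le1/10$ to be a small constant multiple of $\eta/B$. The reference policy $\pi$ replaces discarded jobs by ghosts.

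*Step 1: classes.* Discard the jobs with $r_j>1$ and round the other release dates up to multiples of $\xi$. Pad each job with $\xi w_j$ units of idle time. Write $P_j$ for the padded duration and $p_j$ for its mean. The bound $P_j\le2Kp_j$ still holds.

We adapt $\pi$ by pausing for $\xi$ initially, and for $\xi w_j$ whenever it starts a job $j$. Its starts move by at most $2\xi$, and its total work is at most $mB$. By non-anticipation, the expected sum of $p_j$ over the jobs it starts is also at most $mB$.

Round $w_j/p_j\le1/\xi$ down to a multiple $\rho_j$ of $\xi/(mB)$, and replace $w_j$ by $\rho_jp_j$. The reference policy loses an expected weight of at most $\xi$. Discard the jobs with $\rho_j=0$. Every remaining job satisfies

$$P_j\le 2KmB\,w_j/\xi.\tag{2}$$

Jobs with the same release date and the same $\rho_j$ form a *class*. There are at most $\Gamma=(1/\xi+2)mB/\xi^2$ classes.

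*Step 2: heavy and light jobs.* For $\theta\in(0,1]$, define

$$\gamma(\theta)=\min\Big\{\frac{\xi}{2/\theta+1},\ \frac{\xi^2}{3\Gamma+2m}\Big\},\qquad\nu(\theta)=\frac{(\xi\gamma(\theta))^2}{144m^2B}.$$

Let $\theta_0=1$ and $\theta_{l+1}=\xi\nu(\theta_l)/(2KmB)$. For some $l<\lceil1/\xi\rceil$, the jobs with weights in $[\theta_{l+1},\theta_l)$ have total weight at most $\xi$. Discard them, and write $\theta,\gamma,\nu$ for the values at this $l$.

At most $1/\theta$ jobs have weight at least $\theta$; call them *heavy*. The others are *light*, and (2) gives $P_j\le\nu$ for them.

Greedily group the light jobs of class $c$ into $n_c$ *packets*, each with total mean in $[\gamma,\gamma+\nu]$, leaving a total mean below $\gamma$ ungrouped. We claim that

$$\mathbb E\big(\text{light class-}c\text{ work done by }\pi-n_c\gamma\big)^+\le2\gamma.\tag{3}$$

Let $M$ be the total mean of these jobs, so that $n_c\gamma\ge(M-\gamma)(1-\nu/\gamma)$. If $M\ge3mB$, then $n_c\gamma\ge mB$ and the left side of (3) vanishes. Otherwise, their total duration has variance at most $\nu M$. The left side is then at most $\sqrt{3mB\nu}+\gamma+3mB\nu/\gamma\le2\gamma$.

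*Step 3: the slot problem.* Divide time into slots of length $\gamma$. At a slot boundary $t\le3$, each free machine may do one of the following:

- start a released heavy job, which takes $\lceil P_j/\gamma\rceil$ slots and earns $w_j(B-t)$;
- start an unused packet of a released class $c$, which takes one slot and earns $\rho_c\gamma(B-t)$;
- stay idle.

A state consists of the slot, the status and age of each heavy job, and the number of used packets in each class. The number of states is bounded in terms of $m$, $K$ and $\eta$. Backward induction therefore finds an optimal slot policy.

*Step 4: the slot problem has value at least $\Phi(\pi)-O(B\xi)$.* Simulate $\pi$ through time 2, using the heavy jobs of the slot problem and ghosts for all other jobs. When a heavy job finishes in the slot problem, sample its exact duration conditionally on its number of slots.

Cut the simulated run into *phases*. A phase ends after $\gamma$ time units, or earlier if a heavy job completes or $\pi$ decides to start one. Give each phase one full slot, even if the phase has length zero. Each heavy job starts with the slot of its first phase, and its machine is held until its simulated completion.

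After $k$ slots, a heavy job has simulated age at most $k\gamma$. Hence each phase can be computed at the end of its slot, and every machine is free when it is needed. Slot time never lags behind simulated time, so release dates hold. All phases through simulated time $s$ end by time $s+(2/\theta+1)\gamma\le s+\xi$. In particular, heavy jobs are delayed by at most $\xi$.

Let $Y_c$ be the light class-$c$ work simulated so far, capped at $n_c\gamma$. The *backlog* of $c$ is $Y_c$ minus $\gamma$ times the number of its packets started. At the beginning of a slot, go through the machines that are not held by heavy jobs. On each, start a packet of a class whose current backlog is at least $\gamma$, if there is one. This respects supplies and release dates.

The total backlog never exceeds $(\Gamma+m)\gamma$. Indeed, if some available machine gets no packet, then every backlog is below $\gamma$, and the phase adds at most $m\gamma$. Otherwise, the packets started cover all the work that the phase adds.

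By non-anticipation, the expected light weight that $\pi$ starts by time $s$ equals

$$\mathbb E\sum_{j\text{ light}}\rho_jP_j\mathbf 1\{S_j\le s\}.$$

The packets started by time $s+\xi$ match this work, apart from three terms: unfinished work of at most $m\nu$, the excess in (3), and the backlog. Since $\rho_c\le1/\xi$, the expected shortfall in weight is at most $(3\Gamma+2m)\gamma/\xi\le\xi$. Integrating over $s$ proves the claim of this step.

*Step 5: implementation.* Run the optimal slot policy, processing the jobs of each packet consecutively. At the end of a slot, pause until its packets have finished. The expected overrun of a packet is at most $\nu+\sqrt{\nu(\gamma+\nu)}\le3\sqrt{\nu\gamma}$. At most $4m/\gamma$ packets are started, so the total pause $F$ satisfies

$$\mathbb EF\le12m\sqrt{\nu/\gamma}\le\xi.$$

Each job starts within $\gamma+F$ of its slot boundary, and each class-$c$ packet has weight at least $\rho_c\gamma$. Start nothing after real time 4. This cutoff matters only if $F>1/2$, which has probability at most $2\xi$. All started jobs finish by time $4+K\le B$, and the loss is $O(B\xi)$. ∎

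**Proof of Theorem 2.** Fix any policy for the original instance, with start times $S_j^*$ and cost $Z^*$. Put $\sigma_j^*=\max\{S_j^*,\mu_j\}$, so that $\sum_jw_j\mathbb E\sigma_j^*\le Z^*$.

Let $W_k$ be the weight of the jobs that are unstarted when window $k$ begins. Let $Z_k$ be the sum of $w_j\hat S_j$ over these jobs in that window. On the truncated instance, RWP satisfies $\sum_jw_jS_j=\sum_kZ_k$.

Fix $u$ and condition on the history before window $k$. As the reference in Proposition 3, simulate the fixed policy from scratch until time $T_k$. Use ghosts for jobs that are already done or have $\mu_j>T_k$. Extend each truncated outcome by sampling the conditional law of its excess.

The durations of unstarted jobs are independent of the history, so the simulated start times have the law of $S^*$. A remaining job contributes $S_j^*$ if $\sigma_j^*\le T_k$, and $BT_k$ otherwise. The jobs with contribution $S_j^*\le T_{k-1}$ account for at most $T_{k-1}W_k$. Since also $\eta T_k=T_{k-1}$,

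$$\mathbb EZ_k\le2T_{k-1}\mathbb EW_k+\sum_jw_j\,\mathbb E\Big[S_j^*\mathbf 1\{T_{k-1}<S_j^*\le T_k\}+BT_k\mathbf 1\{\sigma_j^*>T_k\}\Big].\tag{4}$$

This holds in the last window too, where $Z_k\le T_{k-1}W_k$. We now use three bounds.

- For $k\ge2$, we have $BT_{k-1}W_k\le Z_{k-1}$, and $2/B\le\varepsilon$.
- For $k=1$, we have $T_0W_1\le\varepsilon Z^*$.
- For any $\sigma>0$, the average over $u$ of $\sum_kT_k\mathbf 1\{T_k<\sigma\}$ is at most $2\sigma/N\le2\varepsilon\sigma/B$.

Summing (4) and averaging over $u$ gives

$$(1-\varepsilon)\,\mathbb E\sum_kZ_k\le\mathbb E\sum_jw_jS_j^*+4\varepsilon Z^*.$$

Applying Proposition 2 and adding $\sum_jw_j\mu_j$ yields a cost of at most $(1+O(\varepsilon))Z^*$. The number of windows is polynomial in the input size.

Finally, use DPR when Theorem 1 applies and RWP otherwise. In the latter case, $m$, $K$ and $1/\eta$ are bounded in terms of Δ and ε. Rescaling ε completes the proof. ∎

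## EC.4. Missing Proofs of Section 4

Let $G(\lambda)=\mathbb E(\mathrm{Poisson}(\lambda)-m)^+$ and $\beta=Q^{-1}$. Then $G'=Q$, so $G$ is convex and $G(\lambda)=\int_0^1(\lambda-\beta(q))^+dq$. The integrand is nonincreasing, which gives

$$\sum_{q\in\{1/2,\,1/4,\,\dots\}}q\,(\lambda-\beta(q))^+\le2G(\lambda).\tag{5}$$

Fix a policy. Write $i\prec j$ if job $i$ precedes job $j$ on the same machine.

**Lemma EC.1 (Marking Inequality).** *Mark each job as a function of its own duration and a private coin. Let $a_j=\Pr[j\text{ is marked}]$ and $b_j=\Pr[\text{some }i\prec j\text{ is marked}]$. Then*

$$G\Big(\sum_ja_j\Big)\le\sum_j\big(a_jb_j+a_j^2/2\big).$$

*Proof.* Let $X$ count the marked jobs. At most $m$ of them are the first marked job on their machine. By non-anticipation, the mark of $j$ is independent of whether some $i\prec j$ is marked. Hence $\mathbb E(X-m)^+\le\sum_ja_jb_j$.

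The marks are independent. Since $1-e^{-a}\le a$, we can couple them with independent variables $X_j\sim\mathrm{Poisson}(a_j)$ so that $j$ is marked whenever $X_j\ge1$. Then $\sum_jX_j\le X+\sum_j(X_j-1)^+$. Finally, $\mathbb E(X_j-1)^+=a_j-1+e^{-a_j}\le a_j^2/2$. ∎

**Proof of Proposition 4.** We may assume that each $e_j=\mathbb EC_j^\pi$ is finite. For now, allow all powers of two as keys. Let $c_j$ be the least power of two that is at least $12e_j$, and let $J_\kappa=\{j:c_j\le\kappa\}$. Define

$$\theta_{j\kappa}=\frac{c_j}{\kappa}\mathbf 1\{j\in J_\kappa\},\qquad s_{j\kappa}=\mathbb E\sum_{i\prec j}\theta_{i\kappa}P_i,\qquad y_{jT}=\Pr[S_j>T]+p_{jT}.$$

Summing geometric series gives

$$\sum_\kappa s_{j\kappa}\le2e_j,\qquad\sum_TT\,y_{jT}\le2e_j.\tag{6}$$

We start each job at key $c_j$ and move some of its probability to larger keys.

*Step 1: one key and one scale.* Fix $\kappa<T$, put $q=\kappa/T$, and drop the subscript $T$. With all sums taken over $j\in J_\kappa$, let

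$$H=\sum p_j,\qquad V=\sum\theta_{j\kappa}v_j,\qquad R=\sum p_j\,s_{j\kappa}/\kappa,\qquad A_\kappa=\sum p_jy_j.$$

Mark a job $j\in J_\kappa$ surely if $P_j>T$, and with probability $\theta_{j\kappa}P_j/T$ otherwise. Mark no other jobs. Then $a_j=p_j+\theta_{j\kappa}v_j$, so $a_j^2/2\le p_j^2+(\theta_{j\kappa}v_j)^2$. Union bounds give

$$b_j+p_j\le y_j+s_{j\kappa}/T,\qquad b_j+\theta_{j\kappa}v_j\le(\mathbb ES_j+\mu_j)/T\le q/2.$$

Lemma EC.1 therefore yields

$$G(H+V)\le A_\kappa+q\,(R+V/2).$$

Set $M_\kappa=H+V/2-R$ and $h_\kappa=(M_\kappa-\beta(q))^+$. If $h_\kappa>0$, then $G'\ge q$ on $[M_\kappa,H+V]$, an interval of length $R+V/2$. In that case $G(M_\kappa)\le A_\kappa$.

*Step 2: all keys at one scale.* For every $\kappa'<T$, we claim that

$$\sum_{\kappa\le\kappa'}(\kappa/T)\,h_\kappa\le2A_{\kappa'}=\sum_{j\in J_{\kappa'}}2p_jy_j.\tag{7}$$

If the left side is positive, let $\lambda$ be the largest $M_\kappa$ with $\kappa\le\kappa'$ and $h_\kappa>0$. Since $A_\kappa$ is nondecreasing, Step 1 gives $G(\lambda)\le A_{\kappa'}$. Now (7) follows from (5).

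View $(\kappa/T)h_\kappa$ as a demand that may be served by the jobs in $J_\kappa$, where job $j$ has supply $2p_jy_j$. The sets $J_\kappa$ are nested, so (7) lets us serve the demands greedily in increasing order of $\kappa$. Restoring the subscript $T$, we obtain $z_{j\kappa T}\ge0$ with

$$\sum_\kappa z_{j\kappa T}\le2y_{jT},\qquad\sum_{j\in J_\kappa}p_{jT}\,z_{j\kappa T}=(\kappa/T)\,h_{\kappa T}.\tag{8}$$

*Step 3: the solution.* For $\kappa\ge c_j$, define

$$d_{j\kappa}=\frac1\kappa\Big(s_{j\kappa}+\sum_{T>\kappa}T\,z_{j\kappa T}\Big).$$

By (6) and (8), $\sum_\kappa\kappa d_{j\kappa}\le6e_j\le c_j/2$. Put $x_{j,2\kappa}=d_{j\kappa}$, and place the remaining probability, which is at least 1/2, on $c_j$. Then $x_{j\kappa}\le\theta_{j\kappa}$ for all $\kappa$, and

$$\sum_\kappa\kappa x_{j\kappa}\le c_j+12e_j\le36e_j.$$

For $j\in J_\kappa$, the probability of a key at most $\kappa$ is at most $1-d_{j\kappa}$. For other jobs it is zero. By (8),

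$$L_{\kappa T}\le H-R-h_{\kappa T}+V/2\le\beta(\kappa/T)\le b(\kappa/T).$$

All keys used are at least $e_j\ge r_j+\mu_j$. Finally, move the probability above $\kappa_{\max}$ down to $\kappa_{\max}$. Only the constraints at this key change. They hold because $L_{\kappa_{\max}T}\le\sum_j\mu_j/T\le\kappa_{\max}/T$ and $Q(\lambda)\le\lambda$. ∎

**Lemma EC.2 (Poisson Tail Comparison).** *If $Y$ is a sum of independent $[0,1]$-valued variables and $\mathbb EY\le\lambda$, then $\Pr[Y\ge m]\le e\,Q(\lambda)$.*

*Proof.* Assume $\lambda>0$ and let $X\sim\mathrm{Poisson}(\lambda)$. A $[0,1]$-valued variable is dominated in convex order by a Poisson variable with the same mean. Hence $\mathbb E(Y-u)^+\le\mathbb E(X-u)^+$ for all real $u$.

The tails $t_k=\Pr[X\ge k]$, $k\in\mathbb Z$, are log-concave. With $c=\ln(t_m/t_{m+1})>0$, it follows that $\Pr[X>z]\le t_me^{-c(z-m)}$ for all real $z$. Integrating from $u=m-1/c$ gives $\mathbb E(X-u)^+\le e\,t_m/c$. Markov's inequality for $(Y-u)^+$ completes the proof. ∎

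**Proof of Theorem 3.** *Step 1: summing over scales.* Fix $\kappa$ and take the scale $T\in[4D\kappa,8D\kappa)$. A job with $x_{j\kappa}>0$ has $\mu_j\le\kappa$. Thus $\mathbb E[P_j\mathbf 1\{P_j>T\}]\le D\mu_j^2/T\le\mu_j/4$, and $v_{jT}\ge3\mu_j/(4T)$.

Markov's inequality for a sum of $m$ unit exponentials gives $Q(2m)\ge1/2$, so $b(\kappa/T)\le2m$. The constraint at $(\kappa,T)$ now implies $\sum_j\mu_jx_{j\kappa}\le43mD\kappa$. Summing over keys and using $p_{jT}+v_{jT}\le\mu_j/T$, we get

$$L_{\kappa T}\le\bar Dm\kappa/T\quad\text{for every scale }T.$$

For $m\ge2$, we have $Q(\lambda)\le\lambda^2/(m(m-1))\le2(\lambda/m)^2$. Use this bound for $T>\bar D^2\kappa$ and the LP constraints for smaller $T$. This gives

$$\sum_{T\ge2\kappa}T\,Q(L_{\kappa T})\le(3\log_2\bar D+2)\,\kappa.\tag{9}$$

*Step 2: the delay caused by one key.* Fix a job $j$ and condition on $\kappa_j$. For $\kappa\le\kappa_j$, consider the jobs before $j$ in the list whose keys are at most $\kappa$. Let $F_\kappa$ be the first time $t\ge\kappa$ at which all of them have started and fewer than $m$ of them are running. Put $F_\kappa=0$ below the smallest allowed key. Then $S_j\le F_{\kappa_j}$.

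Let $t_0=\max\{F_{\kappa/2},\kappa\}$ and $X_\kappa=F_\kappa-t_0$. During $[t_0,F_\kappa)$, these jobs occupy all machines.

Suppose that $X_\kappa\ge3T$, and consider the interval $[t_0+T,t_0+3T)$. A job with key below $\kappa$ started by time $t_0$, so it can run in this interval only if its duration exceeds $T$. No job supplies more than $2T$ units of work there. Hence

$$Y:=\sum_{i\ne j}\Big(\mathbf 1\{\kappa_i\le\kappa,\ P_i>T\}+\frac{P_i}{2T}\,\mathbf 1\{\kappa_i=\kappa,\ P_i\le T\}\Big)\ge m.$$

The summands lie in $[0,1]$ and are independent of each other and of $\kappa_j$. Also, $\mathbb EY\le L_{\kappa T}$. By Lemma EC.2 and (9),

$$\mathbb EX_\kappa\le6\kappa+\sum_{T\ge2\kappa}3T\,\Pr[X_\kappa\ge3T]=O(\kappa\log\bar D).$$

Finally, $S_j\le\sum_{\kappa\le\kappa_j}(\kappa+X_\kappa)$ and $\mu_j\le\kappa_j$. Thus $\mathbb E[C_j\mid\kappa_j]=O(\kappa_j\log\bar D)$, and Proposition 4 gives the approximation ratio. The LP has polynomially many variables and constraints. ∎

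**Proof of Proposition 5.** Take $L$ classes of $r=4^L$ jobs each, so that $n=Lr$. Let $h_k=2^{-(L+k)}$ and $T_k=h_k^{-2}$. A job of class $k\in\{1,\dots,L\}$ has duration $T_k$ with probability $h_k/r$, and zero otherwise. We may take $\Delta=16^L$.

*List policies.* Fix an order. At least $L/2$ classes have at least $r/2$ jobs before the last $n/4$ positions. For each such class $k$, two of these jobs are long with probability at least $h_k^2/32$. In that event, none of the last $n/4$ jobs starts before $T_k$. The largest element of any set of the $T_k$ is at least half their sum. Hence each of the last $n/4$ jobs has expected start time at least $L/128$, and the cost is at least $nL/512$.

*An adaptive policy.* Start the jobs one at a time at time zero until one turns out to be long. It belongs to class $k$ with probability at most $h_k$. Then order the remaining jobs by class, in nonincreasing order of $|l-k|$, and schedule them without idling.

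On two machines, a job's start time is at most the sum of $\min\{P_a,P_b\}$ over the pairs of jobs started before it. We bound the total cost in three parts.

- Pairs containing the first long job contribute at most $\sum_kh_k\sum_l(2|l-k|+1)\,r\,h_l\min\{T_k,T_l\}\le11n$. Here we used $h_kh_l\min\{T_k,T_l\}=2^{-|l-k|}$.
- The other pairs contribute at most $\big(\sum_kh_k\big)\,n\sum_{l\le l'}h_lh_{l'}T_l\le2^{-L}\cdot2Ln\le n$.
- The durations themselves contribute $\sum_kh_kT_k\le2n$.

Thus $\mathrm{OPT}\le14n$, and every list policy loses a factor $\Omega(L)=\Omega(\log\Delta)$. ∎
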